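\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tL}{\widetilde L}
\newcommand{\tmu}{\widetilde\mu}

\begin{document}

\title[Nodes of positive quadrature rules]{The number of nodes of positive quadrature rules on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Counting parameters predicts that a positive quadrature rule with $n$ nodes on a closed $d$-manifold can integrate the first $(d+1)n$ Laplace eigenfunctions, and no more. We prove that, for a generic metric in any dimension $d\ge2$, the resulting lower bound on the number of nodes always holds, and is attained exactly on a set of orders of positive upper density. If an error decaying like any power of the order is tolerated, the least number of nodes obeys a Weyl law on every manifold, with a universal constant smaller than the predicted one. We compute this constant in dimensions $8$ and $24$.
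\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gauss rule with $n$ nodes has $2n$ parameters and integrates $2n$ independent polynomials. In dimension $d$ a rule with $n$ nodes has $(d+1)n$ parameters. Since the work of McLaren \cite{McL} on the sphere, this count has been the expected size of a space that such a rule can integrate exactly. It is supported by computation, see e.g.\ \cite{XG}, and its equal-weight version on $S^2$ is the conjecture of Hardin and Sloane \cite{HS}. Here we establish the count for generic Riemannian metrics, in all dimensions, along a set of orders of positive upper density.

Let $(\M,g)$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, and $L=-\Delta_g$. Let $\phi_0,\phi_1,\dots$ be a real orthonormal basis with $L\phi_j=\lambda_j^2\phi_j$ and $0=\lambda_0<\lambda_1\le\cdots$. A \emph{rule} is a measure
\[
\mu=\sum_{i=1}^n w_i\delta_{x_i},\qquad w_i>0,\qquad \sum_i w_i=\vol(\M),
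\]
and the distinct points $x_i$ are its \emph{nodes}. For $\epsilon\ge0$ we write $N_g(m;\epsilon)$ for the least number of nodes of a rule with
\[
\sum_{j=1}^m\mu(\phi_j)^2\le\epsilon^2,
\]
and put $N_g(m)=N_g(m;0)$. Everything below holds for any choice of the basis. Exactness on $\phi_0,\dots,\phi_m$ imposes $m+1$ conditions, so the predicted value of $N_g(m)$ is $\lceil (m+1)/(d+1)\rceil$.

Tchakaloff's argument \cite{Tch} gives $N_g(m)\le m+1$. Rules with $O(m)$ nodes and equal weights were constructed on spheres by Bondarenko, Radchenko and Viazovska \cite{BRV}, and on general manifolds by Gariboldi and Gigante \cite{GG}. On the round $S^2$ the Gauss product rule has about $m/2$ nodes, and the recent preprint \cite{S2} obtains $(4/(\pi\sqrt3)+o(1))m$ nodes with equal weights. In the other direction, Steinerberger \cite{St} proved that
\begin{equation}\label{eq:St}
N_g(m)\ge(1-o(1))\,m/c_d
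\end{equation}
on every manifold, with explicit constants $c_d$, where $c_2=4$. None of these bounds reaches the predicted value. Our main result is as follows.

\begin{theorem}\label{thm:generic}
Let $\M$ be a closed connected manifold of dimension $d\ge2$. For all $g$ in a residual subset of the space of $C^\infty$ metrics on $\M$ the following holds.
\begin{enumerate}
\item For every $m\ge1$,
\[
N_g(m)\ge\Big\lceil\frac{m+1}{d+1}\Big\rceil .
\]
\item Equality holds for a set of $m$ of positive upper density.
\end{enumerate}
In particular, $\liminf_{m\to\infty}N_g(m)/m=1/(d+1)$.
\end{theorem}

The theorem has two limitations. It does not apply to a metric given in advance, such as the round one, and part (2) does not cover all large $m$. We expect that the second limitation is due to the method.

\begin{conjecture}
For a residual set of metrics, $N_g(m)\sim m/(d+1)$.
\end{conjecture}

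\subsection{Euclidean rules}

The proof rests on the fact that far fewer nodes suffice when a tiny error is allowed. Their number is governed by an extremal problem in $\R^d$. We write $\widehat f(\xi)=\int f(x)e^{-i\xi\cdot x}dx$, denote by $B(R)$ the open ball of radius $R$ about the origin, and put $\omega_d=|B(1)|$.

\begin{definition}
A \emph{Euclidean rule} is a positive tempered measure $\sigma$ on $\R^d$ such that $\sigma(f)=\int f\,dx$ for all Schwartz functions $f$ with $\supp\widehat f\subset B(1)$. Let $a(R)$ be the minimum of $\#(\supp\sigma\cap B(R))$ over all Euclidean rules, and set
\[
\rho_d=\lim_{R\to\infty}\frac{a(R)}{|B(R)|},\qquad
\gamma_d=\frac{\omega_d}{(2\pi)^d\rho_d}.
\]
\end{definition}

Let $\beta_d$ be $2^d$ times the greatest density of a lattice packing of balls in $\R^d$. By Ball's theorem \cite{Ball},
\begin{equation}\label{eq:Ball}
\beta_d\ge2(d-1)\zeta(d)>d+1\qquad(d\ge2).
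\end{equation}

\begin{theorem}\label{thm:Euclid}
The limit $\rho_d$ exists. If $f\ne0$ is a real even Schwartz function with $\widehat f\ge0$ and with $f\le0$ outside $B(1)$, then
\[
\beta_d\le\gamma_d\le\omega_d\,f(0)/\widehat f(0).
\]
In particular $\gamma_8=\beta_8=2\pi^4/3$ and $\gamma_{24}=\beta_{24}=(4\pi)^{12}/12!$.
\end{theorem}

\subsection{Arbitrary metrics}

\begin{theorem}\label{thm:Weyl}
Let $g$ be any smooth metric on $\M$. If $\epsilon_m\to0$ and $\epsilon_m\ge m^{-A}$ for some fixed $A$, then
\[
N_g(m;\epsilon_m)\sim m/\gamma_d .
\]
\end{theorem}

Thus \eqref{eq:St} holds with $c_d=\gamma_d$. For $d=8$ and $d=24$ this is the best possible constant, as the grids $q^{-1}\Lambda/\Lambda$ on the flat torus $\R^d/\Lambda$ show, with $\Lambda$ the $E_8$ or the Leech lattice. The constant $\beta_d$ is also attained by exact rules arbitrarily near every metric.

\begin{theorem}\label{thm:exact}
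For every smooth metric $g$ there are metrics $g_m\to g$ in $C^\infty$ such that $N_{g_m}(m)\le(1+o(1))\,m/\beta_d$.
\end{theorem}

On an $8$-manifold, for example, the best asymptotic number of eigenfunctions per node is $9$ for exact rules and a generic metric. It is $2\pi^4/3=64.9\ldots$ for every metric once an error $m^{-100}$ is accepted.

\subsection{Main ideas and outline}

Section \ref{sec:background} recalls the behaviour of $L$ at the scale of a wavelength, and computes the derivative of the quadrature error with respect to the metric. In Section \ref{sec:Euclid} we prove Theorem \ref{thm:Euclid}. The upper bound there is the linear programming argument for designs of \cite{DGS,Yu}, run with the functions of Cohn and Elkies \cite{CE}. The existence of $\rho_d$, and later the lower bound in Theorem \ref{thm:Weyl}, use the integral-geometric averaging of Nazarov and Sodin \cite{NS}.

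The main work is in Section \ref{sec:local}. The adjoint of the derivative is a tensor-valued distribution, and we show that it is singular at every node. Hence the derivative is surjective. Applied to scaling limits, the same fact gives a right inverse whose norm is polynomial in the frequency.

In Section \ref{sec:global} we patch Euclidean rules together with a partition of unity, a classical device for lattice rules (cf.\ \cite{SV}). The error decays faster than any power of the frequency, so a small change of metric removes it. By \eqref{eq:Ball} the exact rule so obtained has fewer nodes than predicted. We add light nodes one at a time, and use the singularities again to make the system nondegenerate, so that its solution persists on an open set of metrics. The transversality arguments follow the pattern of Uhlenbeck \cite{Uh} and Colin de Verdi\`ere \cite{CdV}.

\section{Background}\label{sec:background}

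We write $O(\lambda^{-\infty})$ for a quantity that is $O(\lambda^{-A})$ for every $A$. By Weyl's law, the number $m(\lambda)$ of indices $j$ with $0<\lambda_j<\lambda$ satisfies
\begin{equation}\label{eq:Weyl}
m(\lambda)\sim(2\pi)^{-d}\omega_d\vol(\M)\lambda^d .
\end{equation}

\subsection{The wavelength scale}

For $\lambda\ge1$ put $\widetilde g=\lambda^2g$, $\tL=\lambda^{-2}L$ and $\tmu=\lambda^d\mu$, and let $\widetilde d$ be the distance of $\widetilde g$. In normal coordinates about arbitrary points $x_\lambda$, the metrics $\widetilde g$ converge in $C^\infty_{\rm loc}$ to the Euclidean metric as $\lambda\to\infty$. For an even smooth function $G$ let $\|G\|_k=\sum_{i\le k}\|G^{(i)}\|_{L^1(\R)}$. The following facts are standard. They come from writing $G(\sqrt{\tL})$ as an integral of the operators $\cos(t\sqrt{\tL})$ and using finite propagation speed \cite{CGT}.

\begin{lemma}\label{lem:calculus}
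Suppose that $\|G\|_k<\infty$ for all $k$.
\begin{enumerate}
\item There is $k=k(d)$ such that for $u\in C_c^\infty(B(R))$, placed on $\M$ by the coordinates above,
\[
|G(\sqrt{\tL})u(y)|\le C_R\|G\|_k\|u\|_{C^k}(1+\widetilde d(x_\lambda,y))^{-d-2}.
\]
Moreover $G(\sqrt{\tL})u\to G(\sqrt{-\Delta})u$ locally uniformly.
\item Let $\supp G\subset[-2,2]$. For each $r$ there is $k$ such that the kernel of $G(\sqrt{\tL})$ and its derivatives of order at most $r$ are bounded by $C\|G\|_k(1+\widetilde d(x,y))^{-d-2}$. They converge locally uniformly to their Euclidean counterparts.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:micro}
Let $\eta>0$, and let $\chi$ be smooth and compactly supported in a chart where $|\xi|_g\ge|\xi|/(1+\eta)$ for all covectors. Then for every $A$,
\[
|\widehat{\chi\phi_j}(\xi)|\le C_{A,\chi,\eta}(1+|\xi|)^{-A}
\qquad\text{whenever }|\xi|\ge(1+\eta)^2\lambda_j .
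\]
\end{lemma}

\begin{proof}
Here $|\xi|_g^2-\lambda_j^2\ge c|\xi|^2$. Dividing repeatedly by this symbol, we find a compactly supported amplitude $b$ with
\[
(L-\lambda_j^2)(be^{-i\xi\cdot x})=\chi(\det g)^{-1/2}e^{-i\xi\cdot x}+O(|\xi|^{-A}).
\]
Now integrate against $\phi_j$.
\end{proof}

\subsection{Varying the metric}

Suppose that $\lambda_m<\lambda_{m+1}$. Let $E^m_g$ be the span of $\phi_1,\dots,\phi_m$, and $\Pi^m_g$ the spectral projector onto it. The projector depends smoothly on the metric near $g$, and $\Pi^m_{g'}$ maps $E^m_g$ isomorphically onto $E^m_{g'}$. With $\odot$ denoting the symmetrised tensor product, put
\[
T(P,u)=dP\odot du-\tfrac12\big(\nabla P\cdot\nabla u-(LP)\,u\big)g .
\]
Let a dot denote the derivative in the direction of a smooth symmetric tensor $h$. Differentiating $\int(LP)u=\int\nabla P\cdot\nabla u$ gives
\begin{equation}\label{eq:Ldot}
\int(\dot LP)\,u=-\int\langle h,T(P,u)\rangle .
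\end{equation}
For $1\le j\le m$, first order perturbation theory gives
\[
\dot\Pi^m\phi_j=\sum_{k=0\text{ or }k>m}\frac{\phi_k}{\lambda_k^2-\lambda_j^2}\int\langle h,T(\phi_j,\phi_k)\rangle .
\]
Expand the denominators with $k>m$ in geometric series. For $P\in E^m_g$ and any distribution $\nu$ we get
\begin{equation}\label{eq:derivative}
\nu(\dot\Pi^mP)=\int\langle h,S_m(P,\nu)\rangle,
\end{equation}
where
\begin{equation}\label{eq:S}
S_m(P,\nu)=-\frac{\nu(1)}{2\vol(\M)}Pg+\sum_{l\ge0}T(L^lP,V_l),
\qquad V_l=\sum_{k>m}\frac{\nu(\phi_k)}{\lambda_k^{2l+2}}\phi_k .
\end{equation}
Note that $LV_0-\nu$ is smooth and $LV_l=V_{l-1}$. For each $r$, a sufficiently distant tail of the series in $l$ converges in $C^r$. In particular $S_m(P,\nu)$ is smooth off $\supp\nu$.

\section{Density of nodes of Euclidean rules}\label{sec:Euclid}

Test a Euclidean rule $\sigma$ against the translates of a fixed nonnegative function with spectrum in $B(1)$. This shows that its mass on unit balls is bounded by a constant depending only on $d$. Consequently
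\begin{equation}\label{eq:approx}
\Big|\sigma(f)-\int f\,dx\Big|\le C\sup_x\,(1+|x|)^{d+1}|f(x)-f_1(x)|
\end{equation}
for all Schwartz functions $f,f_1$ with $\supp\widehat{f_1}\subset B(1)$.

\begin{proof}[Proof of Theorem \ref{thm:Euclid}]
Translates of Euclidean rules are Euclidean rules. So if $\sigma$ attains $a(R)$ and $r<R$, then
\[
a(R)|B(r)|\ge\int_{B(R-r)}\#\big(\supp\sigma\cap(x+B(r))\big)\,dx\ge a(r)|B(R-r)| .
\]
Therefore $a(R)/|B(R)|$ tends to its supremum.

Take an optimal packing lattice with minimal distance $1$. Its covolume is $\omega_d/\beta_d$. By Poisson summation, a multiple of the counting measure on $2\pi$ times its dual is a Euclidean rule. We call it the \emph{lattice rule}. Its support has density $\omega_d/((2\pi)^d\beta_d)$, whence $\gamma_d\ge\beta_d$.

For the upper bound fix $b>1$ and put $f_b(\xi)=f(b\xi)$. Let $\sigma$ attain $a(R)$, let $0\le\chi\in C_c^\infty(B(1))$, and put $\nu=\chi(\cdot/R)\sigma$. By \eqref{eq:approx},
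\[
\widehat\nu(\xi)=R^d\widehat\chi(R\xi)+O(R^{-\infty})\qquad(|\xi|\le1/b).
\]
We have $\widehat{f_b}\ge0$, and $f_b\le0$ for $|\xi|\ge1/b$. So the Cauchy--Schwarz inequality gives
\begin{align*}
\widehat{f_b}(0)\frac{\nu(1)^2}{a(R)}
&\le\iint\widehat{f_b}(x-y)\,d\nu(x)\,d\nu(y)=\int f_b|\widehat\nu|^2\\
&\le(2\pi)^dR^d\Big(f(0)\int\chi^2+o(1)\Big).
\end{align*}
Let $R\to\infty$, then let $\chi$ tend to the indicator of $B(1)$ and $b\to1$. We obtain $(2\pi)^d\rho_d\ge\widehat f(0)/f(0)$, as required.

The resulting upper bound is $2^d$ times the Cohn--Elkies bound for the packing density \cite{CE}. In dimensions $8$ and $24$ there are Schwartz functions for which that bound equals the lattice densities $\pi^4/384$ and $\pi^{12}/12!$ respectively \cite{Vi,CKMRV}.
\end{proof}

\section{Local results}\label{sec:local}

\subsection{Statements}

\begin{proposition}\label{prop:singular}
Let $\lambda_m<\lambda_{m+1}$ and $P\in E_g^m$. Suppose that, near a point $x$, the distribution $\nu$ is a nonzero combination of $\delta_x$ and its first derivatives. If $S_m(P,\nu)$ is smooth near $x$, then $P=0$.
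\end{proposition}

We also need a version that is uniform in the frequency. Fix $0<\eta<1$. A family of rules $\mu=\mu_\lambda$, indexed by an unbounded set of $\lambda$, is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] each ball of radius $1/\lambda$ contains at most $C$ nodes, and all weights are at most $C\lambda^{-d}$;
\item[(A2)] $\mu(\phi_j)=O(\lambda^{-\infty})$ uniformly for $0<\lambda_j\le(1+\eta)\lambda$;
\item[(A3)] $\dist(\lambda^2,\operatorname{spec}L)\ge\lambda^{-d}$.
\end{enumerate}

\begin{proposition}\label{prop:uniform}
For an admissible family and any integer $s\ge0$ there is $c>0$ with the following property. For all large $\lambda$, $m=m(\lambda)$ and $P\in E_g^m$,
\[
\sup_{\|h\|_{C^s}\le1}\int\langle h,S_m(P,\mu)\rangle\ge c\lambda^{-s-d}\|P\|_\infty ,
\]
the supremum being over smooth symmetric tensors.
\end{proposition}

Both propositions follow from the next lemma, which is proved in Section \ref{sec:symbol}. A smooth function is \emph{flat} at a point if it vanishes there to infinite order.

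\begin{lemma}\label{lem:symbol}
Consider a smooth metric near $0\in\R^d$, $d\ge2$, and a distribution $\nu=a\delta_0+\partial_v\delta_0\ne0$. Let $V_l$, $l\ge0$, be distributions such that $LV_0-\nu$ and all $LV_l-V_{l-1}$ are smooth. Let $P$ be smooth, with $LP$ not flat at $0$. Then there is $r$ such that, for all large $J$, the tensor $\sum_{l\le J}T(L^lP,V_l)$ is not of class $C^r$ near $0$.
\end{lemma}

\subsection{Proofs of the propositions assuming Lemma \ref{lem:symbol}}

\begin{proof}[Proof of Proposition \ref{prop:singular}]
The distant tails of \eqref{eq:S} are as smooth as we please, so the lemma shows that $LP$ is flat at $x$. Then so is $L^lP$ for every $l\ge1$. The component of $P$ in each eigenspace is a linear combination of these functions, so it is flat too. It vanishes by strong unique continuation \cite{Ar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
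We work with $\widetilde g$ and $\tmu$, and write $\widetilde S$ for the corresponding tensor \eqref{eq:S}. By \eqref{eq:derivative} and scaling, it suffices to bound the rescaled supremum below by $c\|P\|_\infty$.

Suppose this fails. Then there are $\lambda\to\infty$ and $P=P_\lambda$ with $\|P\|_\infty=1$ for which the rescaled supremum tends to $0$. Centre the coordinates at a point where $|P|=1$. Then $\widetilde S\to0$ as distributions on $\R^d$.

Let $\theta$ be even and smooth, with $\theta(t)=0$ for $|t|\le1+\eta/2$ and $\theta(t)=1$ for $|t|\ge1+\eta$. Put $F_l(t)=\theta(t)t^{-2l-2}$. Replacing $V_l$ by $F_l(\sqrt{\tL})\tmu$ affects only the modes with $\lambda<\lambda_k\le(1+\eta)\lambda$. By (A2) and (A3), it changes $\widetilde S$ by $O(\lambda^{-\infty})$. Hence
\begin{equation}\label{eq:series}
-\tfrac12P\widetilde g+\sum_{l\ge0}T\big(\tL^lP,\,F_l(\sqrt{\tL})\tmu\big)\longrightarrow0 .
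\end{equation}

Let $G$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $|t|\le1+\eta/4$. Then $P=G(\sqrt{\tL})P$. Applying Lemma \ref{lem:calculus}(2) to $t^{2l}G(t)$, and estimating $F_l$ directly, we find for each $k$ that
\begin{equation}\label{eq:geometric}
\|\tL^lP\|_{C^k}\le C(l+1)^C(1+\eta/4)^{2l},\qquad
\|F_l\|_k\le C(l+1)^C(1+\eta/2)^{-2l}.
\end{equation}

Along a subsequence, $P\to P_\infty$ in $C^\infty_{\rm loc}$ and $\tmu\to\sigma$ vaguely. The function $P_\infty$ is bounded, $|P_\infty(0)|=1$, and $P_\infty=G(\sqrt{-\Delta})P_\infty$. In particular it is real analytic. By (A1) the measure $\sigma$ has bounded mass on unit balls and locally finite support. By (A2) and Lemma \ref{lem:calculus} we have $G(\sqrt{-\Delta})\sigma=1$, so $\sigma\ne0$. Thus $\sigma$ has an isolated atom.

Pair \eqref{eq:series} with a fixed test tensor. By Lemma \ref{lem:calculus}(1), (A1) and \eqref{eq:geometric}, each term converges, and the terms are dominated by a convergent series. Therefore
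\begin{equation}\label{eq:limit}
\sum_{l\ge0}T\big((-\Delta)^lP_\infty,\,F_l(\sqrt{-\Delta})\sigma\big)=\tfrac12P_\infty\,\mathrm{Id}.
\end{equation}
For each $r$, the distant tails of this series converge in $C^r$. Indeed, for large $l$ the kernel of $F_l(\sqrt{-\Delta})$ and its first $r+1$ derivatives are bounded by $C(l+1)^C(1+\eta/2)^{-2l}(1+|x|)^{-d-1}$.

Lemma \ref{lem:symbol} now shows that $\Delta P_\infty$ is flat at the atom. So $\Delta P_\infty=0$ by analyticity, and $P_\infty$ is constant by Liouville's theorem. The left side of \eqref{eq:limit} then vanishes and the right side does not, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:symbol}}\label{sec:symbol}

We use the following remark twice. If $v\ne0$ and $q$ is a homogeneous polynomial of degree $k\ge1$, then
\begin{equation}\label{eq:ODE}
2k(v\cdot x)\,q=|x|^2\partial_vq\quad\Longrightarrow\quad q=0 .
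\end{equation}
Indeed, $q|x|^{-2k}$ is then constant on the lines parallel to $v$ that miss the origin, and it tends to zero at infinity.

Take normal coordinates at $0$. Put $s(\zeta)=v\cdot\zeta$ and $e=1$ if $v\ne0$, and $s=1$ and $e=0$ if $v=0$. Modulo smooth functions, $V_l$ is a parametrix of $L^{l+1}$ applied to $\nu$. So the Fourier transform of a localisation of $V_l$ is a classical symbol \cite[\S18.1--18.2]{Ho}. Its principal part is $s(\zeta)|\zeta|^{-2l-2}$, up to a nonzero factor independent of $l$.

Multiplication by a smooth function with leading Taylor term $p$ lowers the order by $\deg p$, and acts on the principal part as $p(i\partial_\zeta)$. It suffices to exhibit a nonzero homogeneous term, independent of large $J$, in the symbol of $\sum_{l\le J}T(L^lP,V_l)$.

\subsubsection*{The principal symbol for $d\ge3$}
Adding a constant to $P$ changes nothing, so let $P(0)=0$. Let $p\ne0$ be the leading Taylor term of $P$, of degree $K\ge1$. The Taylor series of $L^lP$ has no terms of degree below $K-2l$, and its term of that degree is $(-\Delta)^lp$. Hence every summand has order at most $e-K$, and those with $2l+1>K$ have smaller order. The total term of order $e-K$ is the one computed from $p$ and the Euclidean metric.

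To find it, write $p(x)=p(-i\partial_\xi)e^{i\xi\cdot x}|_{\xi=0}$ and sum the geometric series in $l$. The term is, up to a nonzero constant,
\[
p(\partial_\xi)\Big|_{\xi=0}\;
\frac{-\xi\odot(\zeta-\xi)+\frac12(\xi\cdot\zeta)\,\mathrm{Id}}{|\zeta-\xi|^2-|\xi|^2}\;s(\zeta-\xi).
\]
Suppose that it vanishes for all $\zeta\ne0$. We show that $p=0$.

Take orthonormal vectors $\zeta,\tau$, evaluate the tensor on $(\tau,\tau)$, and put $t=\xi\cdot\zeta$. The fraction becomes
\[
\frac{(\xi\cdot\tau)^2+t/2}{1-2t}=\frac t2+\sum_{n\ge2}(2t)^{n-2}\big((\xi\cdot\tau)^2+t^2\big).
\]
Let $H$ be the plane spanned by $\zeta$ and $\tau$, and $\Delta_H=\partial_\zeta^2+\partial_\tau^2$. For $q$ homogeneous of degree $n\ge2$,
\[
q(\partial_\xi)\big[t^{n-2}((\xi\cdot\tau)^2+t^2)\big]=(n-2)!\,(\Delta_Hq)(\zeta).
\]
Also $p(\partial_\xi)[(v\cdot\xi)F]=(\partial_vp)(\partial_\xi)F$ at $\xi=0$, for any smooth $F$.

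If $K=1$, the condition reads $s(\zeta)p(\zeta)=0$, so $p=0$.

If $K=2$ and $v\ne0$, it reads $(v\cdot\zeta)\Delta_Hp=\frac12\partial_vp(\zeta)$. So the number $\Delta_Hp$ is the same for all planes through any given $\zeta\not\perp v$, and hence for all planes. As $d\ge3$, this gives $p=c|x|^2$. The condition becomes $4c=c$, so $p=0$.

In the remaining cases we obtain, on every plane $H$ through the origin,
\begin{equation}\label{eq:planes}
\begin{aligned}
\Delta_Hp&=0&&(v=0,\ K\ge2),\\
2(K-2)(v\cdot x)\Delta_Hp&=|x|^2\Delta_H\partial_vp&&(v\ne0,\ K\ge3).
\end{aligned}
\end{equation}
Either way $\Delta_Hp$ vanishes at the complex point $z=\zeta+i\tau$ (by continuity if $H\perp v$). Since $\Delta_H=(\partial_\zeta+i\partial_\tau)(\partial_\zeta-i\partial_\tau)$, Euler's identity gives $\Delta_Hp(z)=(K-1)\,\bar z\cdot\nabla p(z)$. Thus
\[
\bar z\cdot\nabla p(z)=0\quad\text{on}\quad\mathcal N=\{z\in\C^d\setminus\{0\}:\ z\cdot z=0\}.
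\]
For $d\ge3$ the complex manifold $\mathcal N$ is connected. The holomorphic function $w\cdot\nabla p(z)$ on $\mathcal N\times\mathcal N$ vanishes on the maximal totally real submanifold $\{w=\bar z\}$, and so vanishes identically. Taking $w=z$ shows that $p=0$ on $\mathcal N$. Hence the restriction of $p$ to every plane $H$ is divisible by $|x|^2$.

Now let $H$ contain $v$. Then $p|_H$ is harmonic, by \eqref{eq:planes} and, when $v\ne0$, by \eqref{eq:ODE} applied to $\Delta_Hp|_H$. A harmonic polynomial divisible by $|x|^2$ is zero. These planes cover $\R^d$, so $p=0$.

\subsubsection*{The case $d=2$}
Here $\tr T(P,u)=(LP)u$, so the trace of our tensor is $\sum_{l\le J}(L^{l+1}P)V_l$. Let $q\ne0$ be the leading Taylor term of $LP$, of degree $K\ge0$. As before, the term of order $e-K-2$ in the symbol of the trace is, on $|\zeta|=1$, a nonzero multiple of
\[
q(\partial_\xi)\Big|_{\xi=0}\ \frac{s(\zeta-\xi)}{1-2\xi\cdot\zeta}.
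\]
If $v=0$ or $K=0$, this is a nonzero multiple of $s(\zeta)q(\zeta)$. Otherwise it is a nonzero multiple of $2K(v\cdot\zeta)q(\zeta)-\partial_vq(\zeta)$, which does not vanish identically by \eqref{eq:ODE}. \qed

\section{Global results}\label{sec:global}

\subsection{Proofs of Theorems \ref{thm:generic}, \ref{thm:Weyl} and \ref{thm:exact}}

We deduce the theorems from three propositions, which are proved in the following subsections.

\begin{proposition}\label{prop:near}
For each $\delta>0$ there are $\eta>0$ and, for all large $\lambda$, rules satisfying \textup{(A2)} with at most $(1+\delta)m(\lambda)/\gamma_d$ nodes. There are also rules satisfying \textup{(A1)} and \textup{(A2)} with at most $(1+\delta)m(\lambda)/\beta_d$ nodes.
\end{proposition}

\begin{proposition}\label{prop:correct}
Let $\mu_\lambda$ be an admissible family, and fix $s$. For all large $\lambda$ there is a smooth metric $g'$ with $\|g'-g\|_{C^s}=O(\lambda^{-\infty})$ such that, with $m=m(\lambda)$, we have $\lambda_m(g')<\lambda_{m+1}(g')$ and $\mu_\lambda$ annihilates $E^m_{g'}$.
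\end{proposition}

Call a metric $g$ \emph{$(m,n)$-exact} if $\lambda_m<\lambda_{m+1}$ and some positive measure with exactly $n$ points in its support annihilates $E_g^m$. A multiple of that measure is a rule, so $N_g(m)\le n$ in this case.

\begin{proposition}\label{prop:open}
Let $g$ be $(m,n)$-exact, with $(d+1)n\le m$. Every neighbourhood of $g$ contains an open set $\mathcal U$ of metrics such that $\mathcal U$ contains an $(m,n+1)$-exact metric, and $N_{g'}((d+1)n)\le n+1$ for all $g'\in\mathcal U$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By \eqref{eq:Weyl}, every sufficiently distant interval of length one contains a $\lambda$ satisfying (A3). Apply Propositions \ref{prop:near} and \ref{prop:correct} with such a $\lambda\in(\lambda_m,\lambda_m+1)$. Then let $\delta\to0$ and $s\to\infty$ slowly with $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
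(1) Fix $m$ and $n$ with $(d+1)n\le m$. The metrics with $\lambda_m<\lambda_{m+1}$ form an open dense set $\mathcal O$ \cite{Uh}. The probability measures supported on exactly $n$ points form a manifold of dimension $(d+1)n-1<m$. Let $\mathcal K$ be a compact subset of it. The metrics in $\mathcal O$ for which some $\mu\in\mathcal K$ annihilates $E_g^m$ form a relatively closed set. It suffices to show that this set has no interior.

Let $g$ belong to it, and consider the map
\[
(h,\mu)\longmapsto\mu\circ\Pi^m_{g+h}\in(E_g^m)^* .
\]
By \eqref{eq:derivative} and Proposition \ref{prop:singular}, its derivative in $h$ at $h=0$ is surjective for every $\mu$. By compactness, there is a finite-dimensional space $W$ of smooth tensors such that the map restricted to $h\in W$ is a submersion near $\{0\}\times\mathcal K$. Its zero set there has dimension less than $\dim W$, so it projects to a null subset of $W$. This proves (1).

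(2) By \eqref{eq:Ball} we can fix $c>0$ with $(d+1)/\beta_d<1-c$. For $J\ge1$, let $\mathcal G_J$ be the interior of the set of metrics $g$ for which there is $n_1\ge J$ with
\begin{equation}\label{eq:window}
N_g((d+1)n)\le n+1\qquad\text{for all }n\text{ with }(1-c)n_1\le n\le n_1 .
\end{equation}
We claim that $\mathcal G_J$ is dense. By Propositions \ref{prop:near} and \ref{prop:correct}, every nonempty open set of metrics contains an $(m,n_0)$-exact metric, where $n_1=\lfloor m/(d+1)\rfloor\ge J$ and $n_0\le(1-c)n_1$. Apply Proposition \ref{prop:open} successively for $n=n_0,\dots,n_1$, each time inside the open set produced before. On the last of these sets \eqref{eq:window} holds, which proves the claim.

For $g\in\bigcap_J\mathcal G_J$, the orders $(d+1)n$ occurring in \eqref{eq:window} have positive upper density. For such an order the lower bound in (1) equals $n+1$.
\end{proof}

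\begin{proof}[Proof of Theorem \ref{thm:Weyl}]
The upper bound follows from Proposition \ref{prop:near} with $\lambda=\lambda_m$.

For the lower bound let $\lambda=\lambda_m$, and let $\mu$ attain $N=N_g(m;\epsilon_m)$. Choose even functions $G_i\in C_c^\infty(-1,1)$ equal to $1$ on $|t|\le1-1/i$. For each $i$,
\begin{equation}\label{eq:L2}
\|G_i(\sqrt L/\lambda)\mu-1\|_{L^2(\M)}\le C_i\epsilon_m\to0 .
\end{equation}
Fix $R$. Let $Z$ be the set of $x\in\M$ such that the open ball of radius $R/\lambda$ about $x$ contains fewer than $a(R)$ nodes. We claim that $\vol(Z)\to0$.

Suppose that $\vol(Z)$ is bounded below along a subsequence. The mean over $x\in\M$ of $\int(1+\widetilde d(x,y))^{-d-1}d\tmu(y)$ is bounded. By Markov's inequality, \eqref{eq:L2} and a diagonal argument, we can choose centres $x_\lambda\in Z$ at which this integral is bounded, and about which $G_i(\sqrt{\tL})\tmu\to1$ in $L^2_{\rm loc}(\R^d)$ for every $i$.

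Let $\sigma$ be a vague limit of $\tmu$ in these coordinates. It is tempered, and Lemma \ref{lem:calculus}(1) gives $G_i(\sqrt{-\Delta})\sigma=1$ for all $i$. So $\sigma$ is a Euclidean rule. But its support has fewer than $a(R)$ points in $B(R)$. This contradiction proves the claim.

Integrating the number of nodes in the ball over its centre, we get
\[
N\,|B(R)|\,\lambda^{-d}\ge(1-o(1))\,a(R)\vol(\M).
\]
Now let $R\to\infty$ and use \eqref{eq:Weyl}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:near}}

Fix a small $\eta>0$. By Vitali's theorem we can cover $\M$ by finitely many open geodesic balls, of radii $r_\alpha$, with $\sum_\alpha|B(r_\alpha)|\le(1+\eta)\vol(\M)$. We take them so small that $|\xi|_g\ge|\xi|/(1+\eta)$ in normal coordinates on each. Let $\chi_\alpha$ be a smooth partition of unity subordinate to this cover.

Put $t=(1+\eta)^4\lambda$, let $\sigma_\alpha$ attain $a(tr_\alpha)$, and define
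\[
\mu(u)=t^{-d}\sum_\alpha\int\big(\chi_\alpha\sqrt{\det g}\;u\big)(y/t)\,d\sigma_\alpha(y).
\]
This is a positive measure, supported on at most $(1+\eta)\rho_d\vol(\M)t^d$ points.

Let $u=\phi_j$ with $\lambda_j\le(1+\eta)\lambda$. By Lemma \ref{lem:micro}, the Fourier transform of each integrand is $O((\lambda|\xi|)^{-\infty})$, with all its derivatives, on $|\xi|\ge1/(1+\eta)$. So \eqref{eq:approx} gives $\mu(\phi_j)=\int\phi_j+O(\lambda^{-\infty})$. After normalising the total mass we obtain a rule satisfying (A2). For small $\eta$, the bound on the number of nodes follows from \eqref{eq:Weyl}.

If every $\sigma_\alpha$ is the lattice rule instead, then $\gamma_d$ is replaced by $\beta_d$, and (A1) holds too. \qed

\subsection{Proof of Proposition \ref{prop:correct}}

Fix an integer $r>d/2$. We may assume that $s\ge r+2$. Give $E=E_g^m$ the $L^2$ norm, and put
\[
\Phi(h)=\mu\circ\Pi^m_{g+h}\in E^* .
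\]
By (A2), $\|\Phi(0)\|=O(\lambda^{-\infty})$.

By (A3) there is a contour of length $O(\lambda^2)$ that encloses exactly $\lambda_1^2,\dots,\lambda_m^2$, and on which the resolvent of $L$ has norm at most $\lambda^C$ from $H^r$ to $H^{r+2}$. The difference $L_{g+h}-L_g:H^{r+2}\to H^r$ is holomorphic in small complex $h\in C^s$, and has norm $O(\|h\|_{C^s})$. Insert the Neumann series in the contour integral for the projector. It follows that, for $\|h\|_{C^s}\le\lambda^{-C}$, the spectral gap persists and $\Phi$ is holomorphic and bounded by $\lambda^C$. Cauchy's estimates give $\|D^2\Phi\|\le\lambda^{C'}$ on the ball of half that radius.

By Proposition \ref{prop:uniform} and duality, $D\Phi(0)$ maps the smooth tensors of the unit ball of $C^s$ onto a set containing the ball of radius $c\lambda^{-s-d}$ in $E^*$. Choosing preimages of an orthonormal basis, we get a linear right inverse $Q$ of $D\Phi(0)$. It has norm at most $\lambda^C$, and its values are smooth tensors.

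For large $\lambda$, the map $y\mapsto y-\Phi(Qy)$ is therefore a contraction of the ball $\|y\|\le2\|\Phi(0)\|$ of $E^*$ into itself. If $y$ is its fixed point, then $g'=g+Qy$ is the required metric. \qed

\subsection{Proof of Proposition \ref{prop:open}}

Let $\mu$ annihilate $E_g^m$, and call the points of its support $x_0,\dots,x_{n-1}$. Choose one more point $x_n$, and put $k=(d+1)n$. Let $\Sigma$ be the set of metrics in the given open neighbourhood for which $\lambda_m<\lambda_{m+1}$ and $\mu$ annihilates $E^m$.

At every metric in $\Sigma$, the derivative of these $m$ constraints is surjective, by Proposition \ref{prop:singular}. The implicit function theorem in finite dimensions shows that every smooth tensor in its kernel is tangent to a smooth curve in $\Sigma$. Hence, at any metric in $\Sigma$:
\begin{enumerate}
\item[($*$)] a tensor-valued distribution that annihilates the tangents of all such curves equals $S_m(P',\mu)$ for some $P'\in E^m$. If it is smooth near $x_0$, it is zero.
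\end{enumerate}
The second assertion is again Proposition \ref{prop:singular}.

\subsubsection*{Step 1: simple eigenvalues}
Choose a metric in $\Sigma$ with the greatest number of distinct values among $\lambda_1,\dots,\lambda_m$. Suppose that two orthonormal eigenfunctions $\phi,\phi'\in E^m$ share an eigenvalue. This eigenvalue cannot split along a curve in $\Sigma$, so its first order perturbation matrix is scalar. By \eqref{eq:Ldot} and ($*$), $T(\phi,\phi')=0$.

Thus $d\phi\odot d\phi'$ is a multiple of the metric at each point. It has a null vector, since $d\ge2$, so it vanishes. Then $T(\phi,\phi')=0$ gives $\phi\phi'=0$, contrary to unique continuation. So $\lambda_1,\dots,\lambda_m$ are simple on a nonempty relatively open subset $\Sigma'$ of $\Sigma$.

\subsubsection*{Step 2: nondegeneracy}
For metrics in $\Sigma'$ consider the linear map
\[
\mathcal J:E^k\to\R^k,\qquad \mathcal JP=\big(P(x_i),dP(x_i)\big)_{i=1}^n ,
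\]
which does not involve $x_0$. Choose a metric in $\Sigma'$ at which its rank is greatest, and suppose that $\mathcal J$ is singular there. Then there is a nonzero $P\in\ker\mathcal J$. There is also a nonzero combination $\nu$ of $\delta_{x_1},\dots,\delta_{x_n}$ and their first derivatives that annihilates $E^k$.

The rank cannot increase along a curve in $\Sigma$, so $\nu(\dot\Pi^kP)=0$ for every such curve. The tensor $S_k(P,\nu)$ is smooth near $x_0$. By \eqref{eq:derivative} and ($*$) it is therefore zero. Proposition \ref{prop:singular}, applied at a point of $\supp\nu$, gives $P=0$. This contradiction shows that $\mathcal J$ is invertible.

\subsubsection*{Step 3: positivity and persistence}
Put $\mu'=\mu+\epsilon\delta_{x_n}$. Since the constraints have surjective derivative, for small $\epsilon>0$ there is a nearby metric $g_1$ such that $\mu'$ annihilates $E^m_{g_1}$. This metric is $(m,n+1)$-exact. It still has $\lambda_k<\lambda_{k+1}$, and $\mathcal J$ is still invertible.

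Keep $x_0$ and its weight fixed. Regard the positions and weights of $x_1,\dots,x_n$ as the $k$ unknowns in the $k$ equations
\[
\sum_{i=0}^nw_i\,(\Pi^k_{g'}P)(x_i)=0,\qquad P\in E^k_{g_1}.
\]
For $g'=g_1$ they are solved by $\mu'$. The Jacobian matrix there is the transpose of $\mathcal J$, with the columns belonging to the position of $x_i$ multiplied by $w_i>0$. So it is invertible. Hence a solution with positive weights exists for all $g'$ in a neighbourhood $\mathcal U$ of $g_1$, and $N_{g'}(k)\le n+1$ on $\mathcal U$. \qed

\section{Final remark: equal weights}

Measures with $n$ equal weights depend on $dn$ parameters. The proof of Theorem \ref{thm:generic}(1) therefore shows that, for a generic metric, an equal-weight rule exact on $\phi_0,\dots,\phi_m$ has at least $m/d$ nodes. This is the count behind the Hardin--Sloane conjecture. We do not prove a matching upper bound, because the partition of unity in Proposition \ref{prop:near} produces unequal weights.

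\end{document}
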